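# Boundary ergodic constants in random media and homogenization of nonlinear oblique boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a fully nonlinear uniformly elliptic equation with a fully nonlinear oblique boundary condition, both with random coefficients. Under finite range of dependence, we prove that the boundary ergodic constant exists in every direction and that the problem homogenizes in every smooth bounded domain, with an algebraic rate. No convexity, symmetry or smallness is assumed. For Neumann and oblique conditions, this settles a problem left open by Feldman, Kim and Souganidis. We also show that, in contrast with interior homogenization, stationarity and ergodicity are not enough.

## 1. Introduction

### 1.1 The problem and previous results

In a bounded domain $U$, under suitable hypotheses, each $\lambda$ determines exactly one $\mu$ for which
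$$F(D^2u,x)=\lambda\ \text{ in }U,\qquad G(Du,x)=\mu\ \text{ on }\partial U$$
has a solution. This *boundary ergodic constant* was studied by Arisawa [2] and by Barles and Da Lio [4]. For semilinear equations, Richou [17] constructed it through ergodic BSDEs and identified it with the optimal long-run cost per unit of boundary local time.

The constant was introduced for homogenization: its half-space version should be the effective boundary condition of an oscillating problem. For equations in nondivergence form, this program has been carried out only in special cases.

* **Periodic media.** Barles, Da Lio, Lions and Souganidis [5] treated half-spaces aligned with the lattice. They noted that general domains were open even for linear equations. Choi and Kim treated $\partial_nu=g(x/\varepsilon)$ in general domains when the effective operator is rotation invariant [9], and oblique conditions in half-spaces [10].
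* **Random media.** The best previous result is due to Feldman, Kim and Souganidis [13]. Their equation $F(D^2u)=0$ is deterministic with constant coefficients, and only the Neumann datum is random. They treat general domains when $F$ is convex or concave, or under a restriction on the ellipticity ratio. For general $F$ they solve the cell problem for checkerboard data satisfying a log-Sobolev inequality. Divergence-form problems in a half-space had been treated by Rhodes [16].

Feldman, Kim and Souganidis write: "Understanding the homogenization in the presence of random oscillations in both the second order term and the boundary data is still open." They also point out that no boundary analogue is known of the subadditive quantity that yields interior homogenization from ergodicity alone [8].

### 1.2 Assumptions

Fix $d\ge2$ and $\Lambda,K\ge1$. For a symmetric matrix $M$ and a unit vector $\nu$, put
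$$\mathcal M(M)=\Lambda\operatorname{tr}M_+-\operatorname{tr}M_-,\qquad \mathcal N_\nu(q)=q\cdot\nu+K|q-(q\cdot\nu)\nu| .$$
Both are subadditive and positively homogeneous. Normals always point inward.

A *medium* is a pair of functions $F(M,y)$ and $G(p,\nu,y)$, with $y\in\mathbb R^d$, satisfying the following conditions.

**(A1)** $F(M+M',y)-F(M,y)\le\mathcal M(M')$ and $G(p+q,\nu,y)-G(p,\nu,y)\le\mathcal N_\nu(q)$.

**(A2)** $|G(0,\nu,y)|\le K$, and
$$|F(M,y)-F(M,z)|\le K(1+|M|)|y-z|,$$
$$|G(p,\nu,y)-G(p,\nu',z)|\le K(1+|p|)(|y-z|+|\nu-\nu'|).$$

**(A3)** $|F-F_\infty|\le K$ for some $F_\infty$ that is positively 1-homogeneous in $M$.

Then $F_\infty(M,y)=\lim_{t\to\infty} F(tM,y)/t$ inherits (A1) and (A2). Condition (A1) includes the normalization $G(p+t\nu,\nu,y)=G(p,\nu,y)+t$. Any Lipschitz, strictly oblique condition takes this form once it is solved for the normal derivative. The class contains the Bellman and Isaacs equations of reflected diffusions without interior drift.

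The medium is random, with the following law.

**(P)** The law of $(F,G)$ is invariant under all translations of $\mathbb R^d$. The restrictions of $(F,G)$ to two sets at distance at least $1$ are independent.

The general-domain results of [13] assume $\phi$-mixing over arbitrary pairs of sets. For stationary lattice fields in dimension at least two, that condition is equivalent to finite range of dependence [6].

### 1.3 Results

As in [13], the cell problem is posed in a strip. Given $p$, $\nu$ and $R\ge1$, let $w_R$ be the bounded solution of
$$\begin{cases}F_\infty(D^2w_R,y)=0&\text{in }\{0<y\cdot\nu<R\},\\ G(p+Dw_R,\nu,y)=0&\text{on }\{y\cdot\nu=0\},\\ w_R=0&\text{on }\{y\cdot\nu=R\}.\end{cases}\tag{1.1}$$
In the control setting, $R$ is the expected boundary local time accumulated before reaching the top. So $w_R(0)/R$ is a cost per unit of local time, as in [17].

**Theorem 1 (the ergodic constant).** *Assume (A1)–(A3) and (P). There are a deterministic function $\overline G(p,\nu)$ and constants $\beta,\gamma\in(0,1)$ and $C$, the constants depending only on $d,\Lambda,K$, such that for all $R,t\ge1$,*
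$$\mathbb P\Big[\sup_{|y|\le R,\ y\cdot\nu\ge0}\big|w_R(y)-\overline G(p,\nu)(R-y\cdot\nu)\big|>Ct(1+|p|)R^{1-\beta}\Big]\le Ce^{-t}.\tag{1.2}$$
*Moreover $\overline G$ satisfies (A1), $|\overline G(0,\nu)|\le K$, and*
$$|\overline G(p,\nu)-\overline G(p,\nu')|\le C(1+|p|)|\nu-\nu'|^\gamma.\tag{1.3}$$

Let $\overline F$ be the effective interior operator of [8].

**Theorem 2 (general domains).** *Assume (A1)–(A3) and (P). Let $U$ be a smooth bounded domain with inward normal $n$, let $f$ be Lipschitz, and let $\lambda\in\mathbb R$.*

*(a) The problems*
$$u^\varepsilon-F(D^2u^\varepsilon,\tfrac x\varepsilon)=f\ \text{ in }U,\qquad G(Du^\varepsilon,n,\tfrac x\varepsilon)=0\ \text{ on }\partial U,$$
$$\bar u-\overline F(D^2\bar u)=f\ \text{ in }U,\qquad \overline G(D\bar u,n)=0\ \text{ on }\partial U$$
*have unique viscosity solutions in $C^1(\overline U)$.*

*(b) There is a unique $\mu^\varepsilon$ for which*
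$$F(D^2u,\tfrac x\varepsilon)+f=\lambda\ \text{ in }U,\qquad G(Du,n,\tfrac x\varepsilon)=\mu^\varepsilon\ \text{ on }\partial U$$
*has a solution in $C^1(\overline U)$. There is likewise a unique $\bar\mu$ for $(\overline F,\overline G)$.*

*(c) There are $\beta_1(d,\Lambda,K)>0$ and $C$ such that, for all $\varepsilon\in(0,1]$,*
$$\mathbb P\Big[\|u^\varepsilon-\bar u\|_{L^\infty(U)}+|\mu^\varepsilon-\bar\mu|>C\varepsilon^{\beta_1}\Big]\le C\exp(-\varepsilon^{-\beta_1}).$$

To our knowledge, Theorems 1 and 2 are new even for linear equations, and even without a rate. The next theorem shows that (P) cannot be weakened to ergodicity, already in the setting of [13].

**Theorem 3 (ergodicity is not enough).** *Let $d=3$ and $F(M)=2\operatorname{tr}M+|M_{11}|-|M_{22}|$. There is a stationary ergodic random field $g$ on $\mathbb R^2$, with $|g|\le1$ and Lipschitz constant at most $1$, with the following property. If $w_R$ is the bounded solution of*
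$$F(D^2w_R)=0\ \text{ in }\{0<y_3<R\},\qquad \partial_3w_R+g=0\ \text{ on }\{y_3=0\},\qquad w_R=0\ \text{ on }\{y_3=R\},$$
*then almost surely $w_R(0)/R$ has no limit as $R\to\infty$. It does not converge in law either.*

We make no claim that the exponents are sharp. We do not treat oscillating Dirichlet data or periodic media.

### 1.4 The idea

The main argument is in Section 3. To each boundary half-ball we attach an upper and a lower local ergodic constant. They depend only on the medium in that half-ball, and they pass from one scale to the next with no localization error. Three deterministic facts hold:

1. One exceptional half-ball has a small effect at the next scale.
2. Every half-ball is favorable to the upper bound or to the lower bound.
3. One favorable half-ball strictly improves that bound at the next scale.

Independence makes two distant exceptions unlikely and one favorable half-ball very likely. The gap between the two bounds therefore contracts geometrically. This argument uses neither subadditivity nor a concentration inequality.

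Tolerating one defect per scale is a familiar device in probabilistic renormalization. Section 5 is a quantitative form of Evans's perturbed test function method [12]. Theorem 3 uses competing rare structures at separated scales, as does Ziliotto's counterexample for Hamilton–Jacobi equations [19].

## 2. Deterministic tools

### 2.1 Conventions and cited results

Write $y=(y',y_d)$, $\Gamma=\{y_d=0\}$ and $D_r(z)=B_r(z)\cap\{y_d\ge0\}$.

In this section $O$ is a smooth domain and $\mathcal N=\mathcal N_{n(x)}$. The operators $F(M,x)$ and $G(p,x)$ satisfy (A1), with $\nu=n(x)$. For some $K'$ and $\gamma\in(0,1]$ they also satisfy
$$\begin{gathered}|F(0,x)|+|G(0,x)|\le K',\qquad |F(M,x)-F(M,z)|\le K'(1+|M|)|x-z|,\\ |G(p,x)-G(p,z)|\le K'(1+|p|)|x-z|^\gamma.\end{gathered}$$

Inequalities are understood in the viscosity sense. Subsolutions are upper semicontinuous and supersolutions are lower semicontinuous. A boundary inequality must hold for every $C^2$ test function touching at a boundary point.

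This is equivalent to the relaxed definition of [11]. Indeed, adding $t\operatorname{dist}(\cdot,\partial O)-A\operatorname{dist}(\cdot,\partial O)^2$ to an upper test function, with $t>0$ small and $A$ large, preserves the contact and violates the interior inequality. So Perron's method and half-relaxed limits are available.

By (A1), if $F(D^2u,x)\ge f$, $G(Du,x)\ge g$ and $\phi\in C^2$, then
$$F(D^2(u-\phi),x)\ge f-\mathcal M(D^2\phi),\qquad G(D(u-\phi),x)\ge g-\mathcal N(D\phi).\tag{2.1}$$

Besides the standard theory in [7, 11], we use four results.

**(H) Weak Harnack inequality** ([7, Theorem 4.8], with inf-convolution and a chain of balls). Let $w\le0$ and $\mathcal M(D^2w)\ge0$ in a connected open set $V$, and let $\Sigma\subset V$ be compact. If $w\le-1$ on a subset of $\Sigma$ of measure at least $m>0$, then $w\le-c$ on $\Sigma$. Here $c=c(d,\Lambda,V,\Sigma,m)>0$.

**(D) Dirichlet boundary estimate** [18, Theorem 1.1]. Let $v$ be continuous in $D_1$, with $\mathcal M(\pm D^2v)\ge0$ and $\|v\|_\infty+\|v|_\Gamma\|_{C^{1,\sigma_0}}\le1$. Then there is an affine $\ell$ with $|D\ell|\le C$ and $|v-\ell|\le C|y|^{1+\sigma_1}$. Here $\sigma_1>0$ and $C$ depend only on $d,\Lambda,\sigma_0$.

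**(W) Well-posedness** ([3]; see [4, proof of Theorem 2.1 and Appendix] for this $x$-dependence of $F$). Let $O$ be bounded, $\gamma=1$, $a>0$, $b\ge0$, and let $f$ be Lipschitz. Then the problem $au-F(D^2u,x)=f$, $G(Du,x)=bu$ satisfies the comparison principle and has a continuous solution.

**(AS) Interior homogenization** [1, Theorem 1.2]. Under the assumptions of Section 1.2, $\overline F$ satisfies (A1), and there is $a_0(d,\Lambda)\in(0,\frac12]$ with the following property. Let $v^\varepsilon$ and $v$ solve $F(D^2v^\varepsilon,x/\varepsilon)=f_0$ and $\overline F(D^2v)=f_0$ in $U$, with $f_0$ Lipschitz and with the same Lipschitz Dirichlet data. Then
$$\mathbb P\big[\|v^\varepsilon-v\|_\infty>C\varepsilon^{a_0}\big]\le Ce^{-1/\varepsilon}.$$

### 2.2 Barriers

Call $O$ *$\eta$-flat in $B_R$* if $O\cap B_R=\{y_d>\psi(y')\}\cap B_R$, where $\psi(0)=0$ and $|D\psi|\le\eta$. We use this notion at other boundary points after a rigid motion. Set $\kappa=1/(8d\Lambda K)$ and
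$$P(y)=\kappa|y'|^2+y_d-\tfrac14y_d^2,\qquad S(y)=\kappa|y'|^2-y_d-\tfrac14y_d^2 .$$
Then $\mathcal M(D^2P)=\mathcal M(D^2S)\le-\frac14$. Also $P\ge\kappa|y|^2$ on $D_1$, and $|S|\le\frac12$ on $B_{1/4}$. Fix $h\in(0,\frac18)$ so small that
$$S\ge h\quad\text{on }\{\tfrac18\le|y|\le\tfrac14,\ |y_d|\le h\}.$$
Fix $\eta_0\in(0,h/2)$ so small that, whenever $O$ is $\eta_0$-flat in $B_1$,
$$\mathcal N(DP)<2\ \text{ and }\ \mathcal N(DS)\le-\tfrac12\ \text{ on }\partial O\cap B_1,\qquad P\ge\tfrac\kappa8\ \text{ on }\overline O\cap\{\tfrac12\le|y|\le1\}.$$

**Lemma 2.1.** *(a) There is $c_1(d,\Lambda,K)\in(0,\frac12)$ with the following property. Let $O$ be $\eta_0$-flat in $B_R$. Suppose that $W\le0$, $\mathcal M(D^2W)\ge0$ and $\mathcal N(DW)\ge t>0$ there. Then $W\le-c_1tR$ on $\overline O\cap B_{c_1R}$.*

*(b) Suppose that $F(D^2u,x)\ge f$ and $G(Du,x)\ge g$, with $f,g$ continuous. If $u(x)\le u(x_0)+q\cdot(x-x_0)+o(|x-x_0|)$ at a point $x_0\in\partial O$, then $G(q,x_0)\ge g(x_0)$.*

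*Proof.* (a) Scale to $R=1$. The function $W-\frac t2(P-\frac\kappa8)$ has no local maximum in $\overline O\cap B_{1/2}$, and it is nonpositive on $\overline O\cap\partial B_{1/2}$. So it is nonpositive. Finally, $P\le\kappa/16$ near $0$.

(b) Suppose not. For large $C$, the function $W=u-q\cdot x+C|x-x_0|^2$ satisfies $\mathcal M(D^2W)\ge0$ and $\mathcal N(DW)\ge t>0$ near $x_0$. By (a), $\sup_{B_r(x_0)}W\ge W(x_0)+c_1tr$ for all small $r$. This contradicts the expansion. ∎

In particular, $C^1$ solutions satisfy their boundary conditions pointwise.

### 2.3 Differences of solutions

The next lemma is a local form of [4, Lemma 4.1]. We include a proof.

**Lemma 2.2.** *Let $\gamma=1$ and let $f_i,g_i$ be continuous. If $F(D^2u,x)\ge f_1$ and $F(D^2v,x)\le f_2$, then $\mathcal M(D^2(u-v))\ge f_1-f_2$.*

*Suppose also that $G(Du,x)\ge g_1$ and $G(Dv,x)\le g_2$. If the boundary is flat, or if $v$ is $C^1$, then $\mathcal N(D(u-v))\ge g_1-g_2$.*

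*Proof.* When $v\in C^1$, the boundary statement follows from Lemma 2.1(b) and (A1). We prove the boundary statement in the flat case. The same proof, on a full ball and with $b=0$ below, gives the interior statement.

Suppose that $u-v-\varphi$ has a strict local maximum at $0\in\Gamma$ and that $\mathcal N(D\varphi(0))<(g_1-g_2)(0)$. After adding $tx_d-Ax_d^2$ to $\varphi$, we also have $\mathcal M(D^2\varphi(0))<(f_1-f_2)(0)$. Replace $u$ by $u-\varphi$ and add constants to $F$ and $G$. By (2.1), there are $\eta>0$ and a small closed half-ball $D$ on which $u-v$ has a strict maximum at $0$ and
$$F(D^2u,x)\ge\eta,\quad G(Du,x)\ge\eta,\qquad F(D^2v,x)\le-\eta,\quad G(Dv,x)\le-\eta .$$

Let $(\bar x,\bar y)$ maximize $u(x)-v(y)-|x'-y'|^2/(2\theta)$ over $x,y\in D$ with $x_d=y_d$. As $\theta\to0$, we have $\bar x,\bar y\to0$ and $|\bar x-\bar y|^2/\theta\to0$. Put $q=(\bar x-\bar y)/\theta$ and $b=-G(q,(\bar x',0))$.

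For $0<\delta<\theta$, let $(x,y)\in D^2$ maximize
$$u(x)-v(y)-\frac{|x'-y'|^2}{2\theta}-\frac{(x_d-y_d)^2}{2\delta}-b(x_d-y_d)-|x-\bar x|^4-|y-\bar y|^4 .$$
As $\delta\to0$, $(x,y)\to(\bar x,\bar y)$. If $x_d=0$, then
$$\eta\le G(q,x)+b-y_d/\delta+o(1)\le o(1).$$
If $y_d=0$, then
$$-\eta\ge G(q,y)+b+x_d/\delta-o(1)\ge-K'(1+|q|)|\bar x-\bar y|-o(1).$$
Both are impossible if $\theta$, and then $\delta$, is small. So $x$ and $y$ are interior points.

By [11, Theorem 3.2], there are matrices $X,Y$ with $F(X,x)\ge\eta/2$, $F(Y,y)\le-\eta/2$ and
$$\xi\cdot X\xi-\zeta\cdot Y\zeta\le\tfrac3\theta|\xi'-\zeta'|^2+\tfrac3\delta(\xi_d-\zeta_d)^2\qquad\text{for all }\xi,\zeta .$$
Thus $X\le Y$. Put $m=\operatorname{tr}(Y-X)$. Let $\xi,e$ be unit vectors with $e_d=0$. The pair $(0,e)$ gives $-e\cdot Xe\le3/\theta+m$. The pair $(\xi+te,\xi)$ then gives
$$2t\,e\cdot X\xi\le m+t^2(6/\theta+m)\qquad\text{for all }t\in\mathbb R.$$
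So every entry of $X$ other than $X_{dd}$ is $O(m+\sqrt{m/\theta})$. Since $F(X,x)\ge0\ge F(X,y)$, ellipticity gives $|X|\le C(1+m+\sqrt{m/\theta})$. Therefore
$$\eta\le F(X,x)-F(Y,y)\le C|x-y|\big(1+m+\sqrt{m/\theta}\big)-m\le C\big(|x-y|+|x-y|^2/\theta\big).$$
Letting $\delta\to0$ and then $\theta\to0$ gives a contradiction. ∎

For strips we use the barrier $T(y)=(C_*+|y'|^2)(3-y_d-y_d^2)$ on $\{0\le y_d\le1\}$. Its Hessian is $-2(C_*+|y'|^2)e_d\otimes e_d+O(1+|y'|)$. So, for $C_*$ large,
$$\mathcal M(D^2T)<0,\qquad \mathcal N(DT)\le-\tfrac12(1+|y|^2)\ \text{ on }\Gamma.\tag{2.2}$$

**Lemma 2.3.** *Let $W$ be bounded in $\{0\le y_d\le R\}$ and nonpositive on the top. Suppose that $\mathcal M(D^2W)\ge0$, and that $\mathcal N(DW)\ge-s(1+|y|^2/R^2)$ on $\Gamma$ for some $s\ge0$. Then $W\le CsR(1+|y|^2/R^2)$.*

*Proof.* Let $s'>2s$. The function $W-s'RT(y/R)$ tends to $-\infty$ at infinity and is negative on the top. By (2.2) it has no local maximum elsewhere. ∎

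Lemmas 2.2 and 2.3 give comparison for (1.1). Put $K_p=2K(1+|p|)$, so that $|G(p,\nu,y)|\le K_p$. Perron's method with the barriers $\pm K_p(R-y\cdot\nu)$ produces $w_R$. By uniqueness and stability, $w_R$ depends continuously, hence measurably, on the medium.

### 2.4 Regularity

The versions of the next estimate that we know assume that $F$ is convex or that $G$ is linear; see [10, 14, 15]. The proof follows the scheme of [7, 14, 15].

**Proposition 2.4.** *Let $0\in\partial O$, and let $u$ be continuous on $\overline O\cap B_1$.*

*(a) If $\mathcal M(\pm D^2u)\ge-A$ and $\mathcal N(\pm Du)\ge-A$, then $[u]_{C^{\sigma_0}(\overline O\cap B_{1/2})}\le C(\operatorname{osc}u+A)$.*

*(b) If $F(D^2u,x)=f$ and $G(Du,x)=0$, then $\|u\|_{C^{1,\sigma}(\overline O\cap B_{1/2})}\le C(1+\|u\|_\infty+\|f\|_\infty)$.*

*The exponents $\sigma_0,\sigma\in(0,1)$ depend only on $d,\Lambda,K$, and $\sigma$ also on $\gamma$. The constants depend in addition on $O$ and, in (b), on $K'$.*

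*Proof.* **Step 1: part (a).** By iteration and the interior Hölder estimate, it suffices to reduce the oscillation by a fixed factor near $0$. After scaling, we may assume that $O$ is $\eta_0$-flat in $B_1$, that $\operatorname{osc}u\le1$, and that $A$ is small.

Replacing $u$ by $\pm u$ plus a constant, we may assume that $-1\le u\le0$ and that $u\le-\frac12$ on half of $B_{1/8}(e_d/2)$. Apply (H) to $u+A(|y|^2-1)$. For small $A$, this gives $u\le-c$ on $\{|y|\le\frac34,\ y_d\ge h\}$.

Hence $u-c(S-h)\le0$ on $\overline O\cap\partial B_{1/4}$. If $A<c/4$, this function has no local maximum in $\overline O\cap B_{1/4}$. So $u\le c(S-h)\le-ch/2$ on a fixed neighborhood of $0$.

**Step 2: the model problem.** Let $F^*(M)$ and $G^*(q)$ satisfy (A1) with $\nu=e_d$ and vanish at $0$. Let $v$ solve $F^*(D^2v)=0$ and $G^*(Dv)=0$ in $D_{1/2}$, with $|v|\le1$.

By Lemma 2.2, part (a) applies with $A=0$ to tangential difference quotients of $v$. Iterating as in [7, Lemma 5.6 and Corollary 5.7] bounds $v|_\Gamma$ in $C^{1,\sigma_0}$ near $0$. By (D), there is an affine $\ell$ with $|D\ell|\le C$ and $|v-\ell|\le C|y|^{1+\sigma_1}$. By Lemma 2.1(b), $G^*(D\ell)=0$.

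**Step 3: approximation.** Fix $\sigma$ smaller than $\sigma_1$, $\gamma$ and the interior $C^{1,\alpha}$ exponent. Choose $\vartheta\in(0,\frac14)$ with $C\vartheta^{1+\sigma_1}\le\frac12\vartheta^{1+\sigma}$. We claim that there is $\eta>0$ with the following property.

Let $O$ be $\eta$-flat in $B_1$. Let $\tilde F,\tilde G$ satisfy (A1) and
$$|\tilde F(M,y)-F^*(M)|\le\eta(1+|M|),\qquad|\tilde G(q,y)-G^*(q)|\le\eta(1+|q|),\tag{2.3}$$
for some pair $(F^*,G^*)$ as in Step 2. Let $|v|\le1$ solve $\tilde F(D^2v,y)=0$ and $\tilde G(Dv,y)=0$. Then some affine $\ell$ satisfies $|D\ell|\le C+1$, $G^*(D\ell)=0$, and $|v-\ell|\le\vartheta^{1+\sigma}$ on $\overline O\cap B_\vartheta$.

Indeed, take counterexamples with $\eta_j\to0$. By Step 1, a subsequence converges to a solution of a model problem. Its affine approximation, corrected by $o(1)y_d$ so that $G_j^*(D\ell)=0$, works for large $j$. This is a contradiction.

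**Step 4: iteration.** Choose coordinates with $n(0)=e_d$. Let $r_k=r_0\vartheta^k$ and $H=r_0^{-2}(1+K'+\|u\|_\infty+\|f\|_\infty)$. We construct affine functions $\ell_k$ with
$$|u-\ell_k|\le Hr_k^{1+\sigma}\text{ on }\overline O\cap B_{r_k},\qquad G(D\ell_k,0)=0,\qquad|D\ell_{k+1}-D\ell_k|\le CHr_k^\sigma,$$
starting from $\ell_0=-G(0,0)y_d$. The last bound implies $1+|D\ell_k|\le CH$.

The function $(u-\ell_k)(r_ky)/(Hr_k^{1+\sigma})$ solves the problem with operators
$$\tilde F(M,y)=\frac{F(Hr_k^{\sigma-1}M,r_ky)-f(r_ky)}{Hr_k^{\sigma-1}},\qquad\tilde G(q,y)=\frac{G(D\ell_k+Hr_k^\sigma q,r_ky)}{Hr_k^\sigma}.$$
These satisfy (2.3) with $F^*=\tilde F(\cdot,0)-\tilde F(0,0)$, $G^*=\tilde G(\cdot,0)$ and $\eta=Cr_0^{\gamma-\sigma}$. For small $r_0$, Step 3 yields $\ell_{k+1}$.

Thus $u$ has a uniform $C^{1,\sigma}$ expansion at each boundary point. Together with the interior estimate [7, Theorem 8.3], this proves (b). ∎

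## 3. Renormalization of local ergodic constants

Fix $p$ and $\nu$, and choose coordinates with $\nu=e_d$. In this section and the next, constants depend only on $d,\Lambda,K$.

### 3.1 The local constants

A *$\mu$-subsolution* is a function $u$ with $F_\infty(D^2u,y)\ge0$ in the interior and $G(p+Du,\nu,y)\ge\mu$ on $\Gamma$. A *$\mu$-supersolution* satisfies the reverse inequalities. For $z\in\Gamma$, define
$$X_r^+(z)=\sup\{\mu:\text{ some $\mu$-subsolution }u\le0\text{ in }D_r(z)\text{ vanishes at a point of }\Gamma\cap\overline B_{r/2}(z)\},$$
$$X_r^-(z)=\inf\{\mu:\text{ some $\mu$-supersolution }v\ge0\text{ in }D_r(z)\text{ vanishes at a point of }\Gamma\cap\overline B_{r/2}(z)\}.$$
Using the function $0$ both as a competitor and as a test function gives $|X_r^\pm|\le K_p$.

The *reflection* $(F,G,p)\mapsto(-F(-\,\cdot),-G(-\,\cdot),-p)$ preserves our assumptions and exchanges $X^+$ with $-X^-$. We therefore prove most statements only for $X^+$.

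Suppose that $u$ is a $\mu$-subsolution in $D_r(z)$ and that $\mathcal M(D^2\phi)\le0$. If $u-\phi$ attains its maximum over $D_r(z)$ on $\Gamma\cap\overline B_{r/2}(z)$, then (2.1) gives
$$\mu\le X_r^+(z)+\sup_{\Gamma\cap B_r(z)}\mathcal N(D\phi).\tag{3.1}$$

Let $Q=B_{c_1/4}(c_1e_d/2)$. For $m\in\mathbb R$ and $\tau>0$, define two events.

* $E_r^+(z)$: some $(m+\tau)$-subsolution $u\le0$ in $D_r(z)$ satisfies $u\ge-c_1\tau r/2$ on at least two thirds of $z+rQ$, in measure.
* $E_r^-(z)$: some $(m-\tau)$-supersolution $v\ge0$ in $D_r(z)$ satisfies $v\le c_1\tau r/2$ on at least two thirds of $z+rQ$.

These objects are measurable functions of the medium restricted to $\overline B_r(z)$. To see this, note that we may replace a competitor $u$ by $\max\{u,A(y_d-r)\}$ with $A$ large. For a locally uniformly convergent sequence of media, the upper half-relaxed limit of such competitors is again a competitor. For $E^+$ this uses $|\limsup A_j|\ge\limsup|A_j|$ for subsets $A_j$ of a ball. So $X_r^+(z)$ is upper semicontinuous and $E_r^+(z)$ is closed.

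By (P), the laws do not depend on $z$. For $r\ge1$, the objects attached to points at mutual distance at least $3r$ are independent.

**Lemma 3.1 (dichotomy).** $E_r^+(z)\cap E_r^-(z)=\emptyset$.

*Proof.* Suppose that both hold. By Lemma 2.2, $W=u-v\le0$ satisfies $\mathcal M(D^2W)\ge0$ and $\mathcal N(DW)\ge2\tau$. By Lemma 2.1, $W\le-2c_1\tau r$ on $z+rQ$. But the two sets in the definitions intersect, and $W\ge-c_1\tau r$ on their intersection. ∎

### 3.2 From one scale to the next

Let $R=Nr$, where $N\ge12$ is a large integer. Let $\mathcal Z$ be a maximal $r/2$-separated subset of $\Gamma\cap B_R$. For large $N$ we have $|\mathcal Z|\le N^d$.

In the next two proofs we rescale by $u\mapsto u(R\,\cdot)/R$, so that $R=1$ and $r=1/N$. This preserves (A1), which is all that those proofs use. Both rely on the following observation.

**(T)** Let $u$ be a $\mu$-subsolution in $D_1$ and let $y_0\in\Gamma\cap\overline B_{1/2}$. Suppose that $\mathcal M(D^2\phi)<0$ on $\overline D_{1/4}(y_0)$, and that $u-\phi<(u-\phi)(y_0)$ wherever $\frac18\le|y-y_0|\le\frac14$. Then (3.1) holds for some $z\in\mathcal Z$ with $B_r(z)\subset B_{1/4}(y_0)$.

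Indeed, the maximum of $u-\phi$ over $\overline D_{1/4}(y_0)$ is attained within distance $\frac18$ of $y_0$. It is not attained at an interior point, because $F_\infty(D^2\phi,y)\le\mathcal M(D^2\phi)<0$. Take $z\in\mathcal Z$ within $r/2$ of the maximum point.

**Lemma 3.2 (one defect).** *There are $\alpha>0$ and $C_0$, independent of $N$, with the following property. Suppose that $X_r^+\le a+b$ on $\mathcal Z$, with $b\ge0$. Suppose that any two points of $\mathcal Z$ where $X_r^+>a$ are at distance less than $3r$. Then*
$$X_R^+(0)\le a+C_0N^{-\alpha}b.$$

*Proof.* We may assume that $b>0$. Choose $z_*\in\mathcal Z$ such that $X^+_r(z)\le a$ whenever $z\in\mathcal Z$ and $|z-z_*|\ge3r$. Put
$$k=\frac1{2K},\qquad\alpha=\frac{k^2}{8\Lambda},\qquad\langle y\rangle=(|y|^2+N^{-2})^{1/2},\qquad\Psi=y_d+k\langle y\rangle,\qquad V=\Psi^{1-\alpha}.$$
The function $\Psi$ is convex. On $\{y_d\ge0\}$ it satisfies $\Psi\ge k\langle y\rangle$, $|D\Psi|\le2$ and $\Delta\Psi\ge k/\langle y\rangle$. Hence
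$$\mathcal M(-D^2V)\le(1-\alpha)\Psi^{-\alpha}\Big(-\frac k{\langle y\rangle}+\frac{4\alpha\Lambda}{k\langle y\rangle}\Big)<0.$$
On $\Gamma$,
$$\mathcal N(-DV)\le(1-\alpha)\Psi^{-\alpha}(-1+Kk)\le-\tfrac14\langle y\rangle^{-\alpha}.$$
Also $0\le V\le4$ on $D_2$.

Let $u$ be a competitor for $X_R^+(0)$, with parameter $\mu$, vanishing at $y_0$. Set $s=20N^{-\alpha}b$ and
$$\phi(y)=s\big[300\kappa^{-1}P(y-y_0)-V(y-z_*)\big].$$
Then $\phi(y_0)\le0$, while $\phi>0$ wherever $\frac18\le|y-y_0|\le\frac14$. So (T) applies and gives a point $z$.

If $|z-z_*|\ge3r$, then (3.1) gives $\mu\le a+600s/\kappa$. Otherwise $\langle y-z_*\rangle\le5/N$ on $B_r(z)$, and
$$\mu\le a+b+600s/\kappa-\tfrac s4(N/5)^\alpha\le a+600s/\kappa.\qquad∎$$

**Lemma 3.3 (gain).** *There is $c_N\in(0,1]$, depending also on $N$, with the following property. Suppose that $X_r^+\le a$ on $\mathcal Z$, and that $E_r^+(z)$ fails for some $z\in\Gamma\cap\overline B_{R/2}$. Then*
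$$X_R^+(0)\le\max\{m+\tau,\ a-c_N\tau\}.$$

*Proof.* Let $u$ be a competitor with $\mu\ge m+\tau$, vanishing at $y_0$. Its restriction to $D_r(z)$ is a nonpositive $(m+\tau)$-subsolution. Since $E_r^+(z)$ fails, $u<-c_1\tau/(2N)$ on at least a third of $z+rQ$. By (H),
$$u\le-2c_N\tau\quad\text{on }\{|y|\le\tfrac34,\ y_d\ge h\}$$
for some $c_N\in(0,1]$.

Take $\phi=2c_N\tau S(\cdot-y_0)$, so that $(u-\phi)(y_0)=0$. Let $\frac18\le|y-y_0|\le\frac14$. If $y_d\le h$, then $\phi(y)>0$. If $y_d\ge h$, then $(u-\phi)(y)\le-c_N\tau$. In both cases $(u-\phi)(y)<0$. Since $\mathcal N(D\phi)\le-c_N\tau$, (T) gives $\mu\le a-c_N\tau$. ∎

### 3.3 Contraction

Put $L=2+d\log N$. Fix $N$ so large that the requirements above hold and
$$C_0N^{-\alpha}\le\tfrac12,\qquad N/12-6L\ge1 .$$
For a random variable $X$, write $X\preceq(a,\delta)$ if
$$\mathbb P[X>a+t\delta]\le e^{-t}\qquad\text{for all }t\ge0.$$
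This relation persists when $a$ or $\delta$ increases. We abbreviate $X_r^\pm=X_r^\pm(0)$.

**Lemma 3.4.** *Let $r\ge1$ and $X_r^+\preceq(a,\delta)$.*

*(i) We have $X^+_{Nr}\preceq(a+L\delta,\frac34\delta)$.*

*(ii) Suppose also that $c_N\tau=N\delta/6$, that $m+\tau\le a-c_N\tau$, and that $\mathbb P[E_r^+(0)]\le\frac12$. Then $X^+_{Nr}\preceq(a-\frac N6\delta+L\delta,\,2\delta)$.*

*Proof.* Fix $t\ge0$ and put $s=t+\log2$. By a union bound, with probability at least $1-e^{-s}$,
$$X_r^+\le a+\delta(s+d\log N)\quad\text{on }\mathcal Z.\tag{3.2}$$

(i) Let $a'=a+\delta(s/2+d\log N)$. Consider the event that $X_r^+>a'$ at two points of $\mathcal Z$ at distance at least $3r$. By independence, its probability is at most
$$N^{2d}\big(e^{-s/2}N^{-d}\big)^2=e^{-s}.$$
So, with probability at least $1-2e^{-s}=1-e^{-t}$, Lemma 3.2 applies with $a'$ and $b=\delta s/2$. It gives
$$X^+_{Nr}\le a+\delta d\log N+\tfrac34\delta s\le a+L\delta+\tfrac34\delta t.$$

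(ii) Choose at least $N/4$ points of $\Gamma\cap\overline B_{R/2}$ on a line, with spacing $3r$. Let $\mathcal A$ be the event that $E_r^+$ holds at all of them. Then $\mathbb P[\mathcal A]\le2^{-N/4}\le e^{-N/6}$.

When (3.2) holds, Lemma 3.2 with $b=0$ and Lemma 3.3 give
$$X_{Nr}^+\le a+\delta(s+d\log N)-\tfrac N6\delta+\tfrac N6\delta\,\mathbf 1_{\mathcal A}.$$
If $s\ge N/6$, the last term is at most $\delta s$. If $s<N/6$, it vanishes outside an event of probability at most $e^{-s}$. In either case, with probability at least $1-e^{-t}$,
$$X^+_{Nr}\le a-\tfrac N6\delta+\delta d\log N+2\delta s\le a-\tfrac N6\delta+L\delta+2\delta t.\qquad∎$$

**Proposition 3.5.** *There are a deterministic number $\overline G=\overline G(p,\nu)$ and constants $\beta\in(0,1)$ and $C$ such that, for $r=N^{4k}$ with $k\ge0$, and for $t\ge0$,*
$$\mathbb P\big[\pm(X_r^\pm-\overline G)>CK_p\,r^{-\beta}(1+t)\big]\le e^{-t}.$$

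*Proof.* Put $A=N/(3c_N)$, which is at least $7$. Let $\mathcal H(r,m,\delta)$ be the statement
$$X_r^+\preceq(m+A\delta,\delta)\qquad\text{and}\qquad-X_r^-\preceq(-m+A\delta,\delta).$$
The statement $\mathcal H(1,0,K_p)$ is true. We claim that $\mathcal H(r,m,\delta)$ implies $\mathcal H(N^4r,m',\delta')$, where $\delta'=(1-1/A)\delta$ and $m'$ is deterministic with $|m'-m|=N\delta/12$.

Take $\tau=A\delta/2$. Then $c_N\tau=N\delta/6$ and $m+\tau\le m+A\delta-c_N\tau$. By Lemma 3.1, one of the events $E_r^\pm(0)$ has probability at most $\frac12$. By reflection, we may assume that it is $E_r^+(0)$.

Apply Lemma 3.4(ii) to $X^+$ and Lemma 3.4(i) to $-X^-$:
$$X^+_{Nr}\preceq\big(m+(A-\tfrac N6+L)\delta,\,2\delta\big),\qquad-X^-_{Nr}\preceq\big(-m+(A+L)\delta,\,2\delta\big).$$
Now apply Lemma 3.4(i) three more times to both. The first parameters increase by $2L\delta(1+\frac34+\frac9{16})\le5L\delta$, and the second parameters become $\frac{27}{32}\delta$. With $m'=m-N\delta/12$, we obtain
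$$\pm X^\pm_{N^4r}\preceq\big(\pm m'+(A-\tfrac N{12}+6L)\delta,\ \tfrac{27}{32}\delta\big).$$
Here $(A-\frac N{12}+6L)\delta\le(A-1)\delta=A\delta'$, and $\frac{27}{32}\delta\le\delta'$. This proves the claim.

By induction, $\mathcal H(N^{4k},m_k,\delta_k)$ holds with $\delta_k=K_p(1-1/A)^k$. The numbers $m_k$ converge to a limit $\overline G$, and $|m_k-\overline G|\le C\delta_k$. Define $\beta$ by $N^{-4\beta}=1-1/A$. ∎

## 4. Proof of Theorem 1

**The estimate (1.2).** Put $\chi=w_R-\overline G\,(R-y_d)$. This function vanishes on the top of the strip and satisfies
$$F_\infty(D^2\chi,y)=0,\qquad G(p+D\chi,\nu,y)=\overline G\ \text{ on }\Gamma.$$

Let $r$ be the largest number of the form $N^{4k}$ with $r\le R$. Let $\mathcal Z$ now be a maximal $r/2$-separated subset of all of $\Gamma$. For $t\ge1$,
$$\sum_{z\in\mathcal Z}e^{-t(1+|z|^2/R^2)}\le Ce^{-t}.$$
By Proposition 3.5, with probability at least $1-Ce^{-t}$,
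$$X_r^+(z)\le\overline G+s(1+|z|^2/R^2)\quad\text{for all }z\in\mathcal Z,\qquad\text{where }s=CtK_pR^{-\beta}.$$

On this event, let $\phi=7sRT(y/R)$. Suppose that $\chi-\phi$ has a positive maximum. By (2.2), it is attained on $\Gamma$, within $r/2$ of some $z\in\mathcal Z$. For $y\in B_r(z)$ we have $1+|z|^2/R^2\le3(1+|y|^2/R^2)$. So (3.1) and (2.2) give
$$\overline G\le X_r^+(z)-\tfrac76s(1+|z|^2/R^2)<\overline G,$$
which is absurd. Hence $\chi\le\phi$. Reflection gives the lower bound, and (1.2) follows.

**Structure of $\overline G$.** If $w_R$ corresponds to $p$, then $w_R+\mathcal N_\nu(q)(R-y_d)$ is a supersolution of (1.1) for $p+q$. Comparison and (1.2) give
$$\overline G(p+q,\nu)\le\overline G(p,\nu)+\mathcal N_\nu(q).$$
The barriers $\pm K(R-y_d)$ give $|\overline G(0,\nu)|\le K$.

**Continuity in $\nu$.** We first show that $\chi$ remains an approximate corrector on nearby surfaces. Let $\sigma$ be the exponent of Proposition 2.4(b) for $\gamma=1$, and put $\eta_R=R^{-2/\sigma}$.

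**Lemma 4.1.** *Fix $p,\nu,y_0$ and $R\ge4$. With probability at least $1-C\exp(-R^{\beta/2})$, there is a $C^1$ function $\chi$ on $B_{R/2}(y_0)\cap\{(y-y_0)\cdot\nu\ge-\eta_R\}$ such that*
$$F_\infty(D^2\chi,y)=0,\qquad|\chi|\le CK_pR^{1-\beta/2},$$
*and*
$$|G(p+D\chi(y),\nu',y)-\overline G(p,\nu)|\le CK_p/R$$
*whenever $|(y-y_0)\cdot\nu|\le\eta_R$ and $|\nu'-\nu|\le\eta_R$.*

*Proof.* Take the function $\chi$ above for the strip translated to the base point $y_0-\eta_R\nu$. The size bound follows from stationarity and (1.2) with $t=R^{\beta/2}$.

Next use the deterministic bound $|w_R|\le K_pR$. Apply Proposition 2.4(b) to $w_R+p\cdot(y-z)$ on unit half-balls centered at boundary points $z$. It gives $\|D\chi\|_{C^\sigma}\le CK_pR$ within distance $\frac14$ of the bottom of the strip.

Compare $y$ with its projection onto the bottom, where the boundary condition holds exactly. By (A1) and (A2), the error is at most $CK_pR(\eta_R^\sigma+\eta_R)\le CK_p/R$. ∎

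It suffices to prove (1.3) when $|\nu-\nu'|$ is small. Define $R$ by $|\nu-\nu'|=\eta_R/R$. With positive probability, Lemma 4.1 with $y_0=0$ provides functions $\chi$ and $\chi'$ for both directions.

Both are defined on the half-ball $B_{R/2}\cap\{y\cdot\nu'\ge0\}$. On its flat part, they satisfy their approximate boundary conditions with the normal $\nu'$. Lemmas 2.2 and 2.1(a), applied to $\pm(\chi-\chi')$, give
$$|\overline G(p,\nu)-\overline G(p,\nu')|\le CK_pR^{-\beta/2}.$$
This is (1.3) with $\gamma=\beta/(2+4/\sigma)$. ∎

## 5. Proof of Theorem 2

Constants $C$ may now depend on $U$, $f$ and $\lambda$. Fix $\zeta\in C^2(\overline U)$ with $D\zeta=-n$ on $\partial U$. After adding a constant, we have $\zeta\ge1+|\mathcal M(D^2\zeta)|$.

### 5.1 Existence and uniqueness

First let $(F,G)$ be as in Section 2, with $\gamma=1$. By (W), the problem in (a) has a solution, and it lies between the barriers $\pm C\zeta$. Proposition 2.4 bounds it in $C^{1,\sigma}(\overline U)$.

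For (b) we follow [2, 4] and solve
$$\delta^2v_\delta-F(D^2v_\delta,x)=f-\lambda,\qquad G(Dv_\delta,x)=\delta v_\delta .$$
The barriers $\pm C(C/\delta-|x|^2)$ give $|\delta v_\delta|\le C$. Hence $\mathcal M(\pm D^2v_\delta)\ge-C$ and $\mathcal N(\pm Dv_\delta)\ge-C$.

These inequalities bound $\operatorname{osc}v_\delta$. Otherwise, normalizing and using Proposition 2.4(a) would give a nonconstant limit $v$ with $\mathcal M(D^2v)\ge0$ and $\mathcal N(Dv)\ge0$. That contradicts the strong maximum principle and Hopf's lemma.

Along a subsequence, $v_\delta-\min v_\delta$ therefore converges uniformly and $\delta v_\delta$ tends to a constant $\mu$. The limit solves the problem in (b), and Proposition 2.4 bounds it in $C^{1,\sigma}$.

This covers the oscillating problems for each fixed $\varepsilon$. The bound $|u^\varepsilon|\le C\zeta$ is uniform in $\varepsilon$.

For the effective problems, mollify $\overline G(q,\cdot)$ on the sphere to obtain $\overline G_j$, and put
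$$G_j(p,x)=p\cdot n+\overline G_j\big(p-(p\cdot n)n,\,n\big).$$
These operators satisfy (A1) and are Lipschitz in $x$. By (1.3), they satisfy the hypotheses of Section 2 with the exponent $\gamma$ of Theorem 1, uniformly in $j$. So the corresponding solutions are bounded in $C^{1,\sigma'}(\overline U)$ for some $\sigma'(d,\Lambda,K)\in(0,1)$. Passing to a limit solves both effective problems in $C^{1,\sigma'}(\overline U)$.

For uniqueness in (a), let $u_1,u_2$ be $C^1$ solutions. Suppose that $u_1-u_2-s\zeta$ has a positive maximum for some $s>0$. At an interior point, Lemma 2.2 would give $s\mathcal M(D^2\zeta)\ge u_1-u_2>s\zeta$, which is false. At a boundary point, $Du_1=Du_2-tn$ with $t\ge s$, which contradicts the boundary condition. So $u_1\le u_2$, and equality follows by symmetry.

In (b), the difference of two solutions attains its maximum on $\partial U$. There $Du_1=Du_2-tn$ with $t\ge0$, so $\mu_1\le\mu_2$. Again equality follows by symmetry.

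### 5.2 The effective boundary inequality

**Lemma 5.1.** *Fix $\varphi\in C^{1,\sigma'}(\overline U)$ and $M\ge1$. There are $\beta_1(d,\Lambda,K)\in(0,a_0]$, a constant $C$, and, for small $\varepsilon$, an event of probability at least $1-C\exp(-\varepsilon^{-\beta_1})$ on which the following holds.*

*Suppose that*
$$F_\infty(D^2u,\tfrac x\varepsilon)\ge-M\ \text{ in }U,\qquad G(Du,n,\tfrac x\varepsilon)\ge\mu\ \text{ on }\partial U,$$
*and that $u-\varphi\le(u-\varphi)(x_0)+M\varepsilon^{a_0}$ on $\overline U$ for some $x_0\in\partial U$. Then*
$$\mu\le\overline G(D\varphi(x_0),n(x_0))+C\varepsilon^{\beta_1}.$$

*Proof.* Put $\rho=\varepsilon^{a_0/2}$, and define $R$ by $\varepsilon R^3=\eta_R$. Then $R$ is a fixed negative power of $\varepsilon$, and $\varepsilon R\le\varepsilon^{4/5}\ll\rho$.

Take an $\varepsilon$-net $\{x_j\}$ of $\partial U$ with at most $C\varepsilon^{1-d}$ points. Our event is that Lemma 4.1 provides a function $\chi_j$ for every triple
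$$(p,\nu,y_0)=(D\varphi(x_j),n(x_j),x_j/\varepsilon).$$
Its probability is at least $1-C\varepsilon^{1-d}\exp(-R^{\beta/2})$.

In $B_R(x_j/\varepsilon)$, the boundary of $U/\varepsilon$ lies within $C\varepsilon R^2<\eta_R$ of its tangent plane, and its normal varies by less than $\eta_R$. So $\chi_j$ is defined on $(\overline U/\varepsilon)\cap B_{R/2}(x_j/\varepsilon)$, and its approximate boundary condition holds on the curved boundary.

Choose coordinates with $n(x_0)=e_d$. Since $\varepsilon^{a_0}=\rho^2$,
$$u(x)\le u(x_0)+D\varphi(x_0)\cdot(x-x_0)+C_1\rho^{1+\sigma'}\quad\text{on }\overline U\cap\overline B_\rho(x_0).$$
Put
$$\phi(x)=D\varphi(x_0)\cdot x+9C_1\kappa^{-1}\rho^{1+\sigma'}P\big((x-x_0)/\rho\big).$$
The maximum of $u-\phi$ over $\overline U\cap\overline B_\rho(x_0)$ is attained at some $x_1\in B_{\rho/2}(x_0)$. For small $\varepsilon$ we have $\mathcal M(D^2\phi)\le-c\rho^{\sigma'-1}<-M$, so $x_1\in\partial U$.

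Choose $x_j$ within $\varepsilon$ of $x_1$. On $B_\rho(x_0)$ we have $|D\phi-D\varphi(x_j)|\le C\rho^{\sigma'}$. Therefore $\tilde u(y)=\varepsilon^{-1}(u-\phi)(\varepsilon y)$ satisfies
$$F_\infty(D^2\tilde u,y)\ge0,\qquad G(D\varphi(x_j)+D\tilde u,n,y)\ge\mu-C\rho^{\sigma'}$$
in $(\overline U/\varepsilon)\cap B_{R/4}(x_1/\varepsilon)$, and it is maximal at the center.

By Lemma 2.2, $W=\tilde u-\chi_j$ satisfies $\mathcal M(D^2W)\ge0$ and
$$\mathcal N(DW)\ge\mu-\overline G(D\varphi(x_j),n(x_j))-C\rho^{\sigma'}-C/R.$$
Also $\sup W-W(x_1/\varepsilon)\le CR^{1-\beta/2}$. Lemma 2.1(a) and the continuity of $\overline G$ now give
$$\mu\le\overline G(D\varphi(x_0),n(x_0))+C\big(\rho^{\sigma'}+\rho^\gamma+R^{-\beta/2}\big).$$
It remains to take $\beta_1$ small enough. ∎

### 5.3 The rate

Let $v^\varepsilon$ solve
$$F(D^2v^\varepsilon,x/\varepsilon)=\bar u-f\ \text{ in }U,\qquad v^\varepsilon=\bar u\ \text{ on }\partial U.$$
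Work on the event where (AS) gives $|v^\varepsilon-\bar u|\le C\varepsilon^{a_0}$, and where Lemma 5.1 holds with $\varphi=\bar u$ and a large $M$.

Put $s=C_2\varepsilon^{\beta_1}$ with $C_2$ large. We may assume that $\varepsilon$ is so small that $s\le1$. Suppose that $u^\varepsilon-v^\varepsilon-s\zeta$ has a positive maximum at $x_0$.

If $x_0\in U$, Lemma 2.2 gives, at $x_0$,
$$s\mathcal M(D^2\zeta)\ge u^\varepsilon-\bar u\ge s\zeta-C\varepsilon^{a_0}.$$
So $s\le C\varepsilon^{a_0}$, which is false for large $C_2$.

If $x_0\in\partial U$, then $u=u^\varepsilon-s\zeta$ satisfies the hypotheses of Lemma 5.1 with $\mu=s$. This uses (A3), the uniform bound on $u^\varepsilon$, and $D\zeta=-n$. Since $\overline G(D\bar u,n)=0$, we get $s\le C\varepsilon^{\beta_1}$, which is again false.

Thus $u^\varepsilon\le\bar u+C\varepsilon^{\beta_1}$. Reflection gives the lower bound.

For the ergodic constants, let $u$ and $\varphi$ solve the oscillating and effective problems in (b). Let $v^\varepsilon$ solve the oscillating equation with Dirichlet data $\varphi$. By Lemma 2.2, $u-v^\varepsilon$ attains its maximum on $\partial U$. Then (AS) and Lemma 5.1 give $\mu^\varepsilon\le\bar\mu+C\varepsilon^{\beta_1}$ with the required probability. Reflection completes the proof. ∎

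## 6. Proof of Theorem 3

The operator $F(M)=2\operatorname{tr}M+|M_{11}|-|M_{22}|$ is positively homogeneous and satisfies (A1) with $\Lambda=3$. Write $w_R[g]$ for the strip solution with datum $g$. Here "periodic" means $L\mathbb Z^2$-periodic in $y'$ for some integer $L$.

We use the following fact twice. A bounded continuous periodic function $W$ with $\mathcal M(D^2W)\ge0$ in the half-space attains its maximum on $\Gamma$. To see this, apply the maximum principle to $W-\delta y_3$ and let $\delta\to0$.

**Step 1: the periodic ergodic constant** (compare [5]). Let $g$ be Lipschitz and periodic. We claim that there are a unique constant $\mathcal E[g]$ and a bounded periodic function $v$ with
$$F(D^2v)=0\text{ in }\{y_3>0\},\qquad\partial_3v+g=\mathcal E[g]\text{ on }\Gamma,\qquad|v|\le CL\|g\|_\infty.$$
We call $v$ a corrector.

Let $m_R$ be the minimum and $o_R$ the oscillation of $w_R[g]$ on $\Gamma$. Then $|m_R|\le R\|g\|_\infty$. By the maximum principle, $v_R=w_R[g]-m_R(1-y_3/R)$ takes values in $[0,o_R]$. For $2L\le\rho\le R$, Proposition 2.4(a) at scale $\rho$ gives
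$$o_R\le C(L/\rho)^{\sigma_0}(o_R+\rho\|g\|_\infty).$$
Taking $\rho$ to be a large multiple of $L$ gives $o_R\le CL\|g\|_\infty$. A subsequential limit of $(v_R,m_R/R)$ provides $(v,\mathcal E[g])$. By Proposition 2.4(b), $v$ is uniformly $C^{1,\sigma}$ up to $\Gamma$.

Apply Lemma 2.1(a), with $R\to\infty$, to a difference of correctors. This shows that $\mathcal E[g]$ is unique and monotone in $g$. It follows that $\mathcal E$ is invariant under translations and dilations of $g$, and that $\mathcal E[a+bg]=a+b\,\mathcal E[g]$ for $b\ge0$. By comparison,
$$|w_R[g]-\mathcal E[g](R-y_3)|\le CL\|g\|_\infty.\tag{6.1}$$
Finally, put $g^*(y_1,y_2)=g(y_2,y_1)$. The symmetry of $F$ gives $\mathcal E[-g^*]=-\mathcal E[g]$.

**Step 2: separated scales.** Let $\Theta(\xi,\eta)$ be Lipschitz and periodic in both variables, and put $\overline\Theta(\eta)=\mathcal E[\Theta(\cdot,\eta)]$. We claim that
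$$\mathcal E[\Theta(j\,\cdot,\cdot)]\to\mathcal E[\overline\Theta]\qquad\text{as the integer }j\to\infty.\tag{6.2}$$

Let $v_j$ and $v$ be correctors for $\Theta(j\,\cdot,\cdot)$ and $\overline\Theta$. Let $x_0\in\Gamma$ maximize $v_j-v$. Let $\chi$ be a corrector for $\Theta(\cdot,x_0)$; it is bounded uniformly in $x_0$. On $D_\rho(x_0)$, with $\rho\le1$, the function
$$W(x)=v_j(x)-Dv(x_0)\cdot x-\chi(jx)/j$$
satisfies
$$\mathcal M(D^2W)\ge0,\qquad\partial_3W\ge\mathcal E[\Theta(j\,\cdot,\cdot)]-\mathcal E[\overline\Theta]-C\rho\ \text{ on }\Gamma,\qquad W\le W(x_0)+C\rho^{1+\sigma}+C/j.$$
By Lemma 2.1(a),
$$\mathcal E[\Theta(j\,\cdot,\cdot)]-\mathcal E[\overline\Theta]\le C\rho^\sigma+C/(j\rho).$$
The lower bound is symmetric. Letting $j\to\infty$ and then $\rho\to0$ proves (6.2).

**Step 3: data with small mean and a large effect.** First we show that $2c_*:=\mathcal E[\cos2\pi y_1]$ is positive. Let $v$ be the corrector, and put
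$$v_0=(2\pi)^{-1}e^{-2\pi y_3}\cos2\pi y_1.$$
Then $W=v_0-v$ satisfies $\mathcal M(D^2W)\ge F(D^2v_0)=|\partial_{11}v_0|$. So $W$ is nonconstant and attains its maximum on $\Gamma$. Since $\partial_3W=-2c_*$ on $\Gamma$, Hopf's lemma gives $c_*>0$.

By (6.2), we can inductively choose integers $1=j_1<j_2<\cdots$ such that
$$\mathcal E\Big[\sum_{i\le l}\cos2\pi j_iy_1\Big]\ge lc_*\qquad\text{for all }l.$$
The function $\psi=\big(l^{-1}\sum_{i\le l}\cos2\pi j_iy_1\big)_+$ takes values in $[0,1]$ and satisfies $\mathcal E[\psi]\ge c_*$. By orthogonality, its mean is at most $l^{-1/2}$.

Using $\psi$ for even $k$ and $\psi^*$ for odd $k$, we obtain $\mathbb Z^2$-periodic Lipschitz functions $\psi_k$ with
$$0\le\psi_k\le1,\qquad\int_{[0,1]^2}\psi_k\le4^{-k},\qquad(-1)^k\mathcal E[(-1)^k\psi_k]\ge c_*.$$

**Step 4: the construction.** Start with $g_0=0$ and $L_0=R_0=1$. Define
$$g_k(y)=\big(1-\psi_k(y/L_k)\big)g_{k-1}(y)+(-1)^k\psi_k(y/L_k),\qquad e_k=\mathcal E[g_k].$$
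Then $|g_k|\le1$ and $|e_k|\le1$. By (6.2) and dilation invariance, as $L_k\to\infty$,
$$e_k\to e_{k-1}+\mathcal E\big[((-1)^k-e_{k-1})\psi_k\big].$$
So we can choose $L_k$ to be a multiple of $L_{k-1}$, so large that
$$|e_k-e_{k-1}|\ge c_*|(-1)^k-e_{k-1}|-2^{-k},\qquad\operatorname{Lip}(\psi_k)R_{k-1}^2/L_k\le4^{-k}.\tag{6.3}$$
By (6.1), we can then choose $R_k\ge2R_{k-1}$ such that
$$|w_{R_k}[g_k]/R_k-e_k|\le2^{-k}\quad\text{on all of }\Gamma.\tag{6.4}$$

The first inequality in (6.3) shows that $(e_k)$ does not converge. The second gives $\operatorname{Lip}(g_k)\le\operatorname{Lip}(g_{k-1})+2\cdot4^{-k}$, so $\operatorname{Lip}(g_k)\le1$ for all $k$.

Let $\Omega$ be the compact group $\varprojlim\mathbb R^2/L_k\mathbb Z^2$, with its Haar probability measure, and write $\omega=(\omega_k)$. The image of $\mathbb R^2$ in $\Omega$ is dense, so the translation action is ergodic. Put $g_k^\omega=g_k(\cdot+\omega_k)$. For $j>k$, the bound on the mean of $\psi_j$ and (6.3) give
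$$\mathbb E\sup_{|y|\le R_k^2}|g_j^\omega-g_{j-1}^\omega|\le4\cdot4^{-j}.$$
Hence $g_j^\omega$ converges locally uniformly, almost surely, to a stationary ergodic field $g$. It satisfies $|g|\le1$ and $\operatorname{Lip}(g)\le1$.

The variables $\Delta_k=\sup_{|y|\le R_k^2}|g-g_k^\omega|$ have summable expectations, so $\Delta_k\to0$ almost surely. On $\Gamma$,
$$|g-g_k^\omega|\le(\Delta_k+2R_k^{-2})(1+|y|^2/R_k^2).$$
Lemmas 2.2 and 2.3, together with (6.4), give
$$\Big|\frac{w_{R_k}[g](0)}{R_k}-e_k\Big|\le2^{-k}+C(\Delta_k+R_k^{-2})\to0\qquad\text{almost surely}.$$
The deterministic sequence $(e_k)$ does not converge, and the theorem follows. ∎
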